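\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[pdfborder={0 0 0}]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathscr C}
\newcommand{\CD}{{\sf CD}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Tan}{{\rm Tan}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\newcommand{\avg}{\mathop{\,\rlap{--}\!\!\int}\nolimits}

\title{Unique normed tangents and rectifiability of metric measure spaces
with coarse Ricci curvature bounded below}
\author{Claude}
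\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a geodesic space carrying a reversible elliptic diffusion with
coarse Ricci curvature bounded below, in the sense of Ollivier, is rectifiable,
and that at almost every point it has a unique tangent, which is a normed space.
We assume neither infinitesimal Hilbertianity nor any smoothness or strict
convexity of the infinitesimal norms. The same conclusions hold for continuum
limits of doubling, non-degenerate, reversible Markov chains with Ollivier
curvature bounded below. In this class the dimension is lower semicontinuous
but, in contrast with $\RCD(K,N)$-spaces, it need not be constant.
\end{abstract}

\tableofcontents

\section{Introduction}

A basic test for a synthetic notion of lower Ricci curvature bound is whether it
reproduces the structure that Cheeger-Colding \cite{CC96,CC} found in limits of
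Riemannian manifolds: flat tangents almost everywhere, and rectifiability. For
the curvature-dimension condition $\CD(K,N)$ of Lott-Villani and Sturm
\cite{LV,St}, reinforced by infinitesimal Hilbertianity to the $\RCD(K,N)$
condition (see \cite{AGS}), this is known. Gigli-Mondino-Rajala \cite{GMR} found
a Euclidean tangent at almost every point and conjectured its uniqueness.
Mondino-Naber \cite{MN} proved uniqueness and rectifiability, the reference
measure was shown to be absolutely continuous in \cite{DMR,GP,KM}, and
Bru\`e-Semola \cite{BS} proved that the dimension is constant.

These works rest on the splitting theorem and on the Bochner inequality, hence
on the Hilbertian assumption. Without it one expects normed tangents, but much
less is known. Rectifiability of $\CD(K,N)$-spaces has been obtained when the
tangents are assumed to be unique, and under non-collapsing assumptions; see
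Magnabosco-Mondino-Rossi \cite{MMR} and Li \cite{Li}.

The other widely used synthetic notion is the coarse Ricci curvature of Ollivier
\cite{Ol}. It concerns a metric space equipped with a random walk, and bounds the
rate at which two copies of the walk separate in the transportation distance
$W_1$. For Brownian motion on a manifold it is equivalent to the usual bound
\cite{vRS}; the continuous time theory is developed in \cite{Ve}. Like the
$\CD(K,N)$ condition it admits all normed spaces, and it also makes sense on
graphs. Its global consequences have been studied intensively, see for instance
\cite{Ol,Mu,Sa,BB,Poly,Doub}. To our knowledge, however, no rectifiability
theorem was available for it. The aim of this paper is to prove one.

Let $(X,\sfd)$ be a proper geodesic space and $\mm$ a Radon measure with full
support. By a \emph{diffusion} we mean a semigroup of Markov kernels
$p_t(x,\cdot)$, $t\ge0$, such that $p_t(x,\d y)\mm(\d x)$ is symmetric. It has
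\emph{coarse Ricci curvature at least $K\in\R$} if
\begin{equation}\label{eq:curv}
W_1\big(p_t(x,\cdot),p_t(y,\cdot)\big)\le e^{-Kt}\sfd(x,y)
\qquad\forall x,y\in X,\ t\ge0.
\end{equation}
The motionless process satisfies \eqref{eq:curv} with $K=0$ on every space, so
some non-degeneracy is needed. We call the diffusion \emph{elliptic} if there are
$\Lambda\ge1$ and $R\in(0,\infty]$ such that for every finite $r\in(0,R]$
\begin{align}
\int\sfd^3(x,z)\,p_{r^2}(x,\d z)&\le\Lambda r^3
&&\forall x\in X,\label{eq:mom}\\
p_{r^2}\big(x,\bar B_{r/8}(y)\big)&\ge\Lambda^{-1}
&&\text{whenever }\sfd(x,y)\le r.\label{eq:hit}
\end{align}
Thus in time $r^2$ the process moves by about $r$, and it can move in any
direction. The kernels are not required to have densities.

\begin{theorem}\label{thm:main}
Assume that $(X,\sfd,\mm)$ carries an elliptic diffusion with coarse Ricci
curvature bounded below. Then:
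\begin{itemize}
\item[(i)] For $\mm$-a.e.\ $x\in X$ there are an integer
$n=n(x)\le\log_8\Lambda$ and a norm $\|\cdot\|_x$ on $\R^n$ such that
\[
\Tan(X,\sfd,\mm,x)=\big\{(\R^n,\|\cdot\|_x,c_x\mathscr L^n,0)\big\},
\]
where $c_x$ is a normalization constant.
\item[(ii)] For every $\eta>0$, up to an $\mm$-negligible set $X$ is a countable
union of Borel sets $U_j$, each $(1+\eta)$-bi-Lipschitz to a subset of a normed
space of finite dimension $n_j$. On $U_j$ the measures $\mm$ and
$\mathscr H^{n_j}$ are mutually absolutely continuous.
\end{itemize}
\end{theorem}

The assumptions hold for the heat flow on $\RCD(K,N)$-spaces, for Brownian motion
on every finite-dimensional normed space, and for any Riemannian heat flow on a
closed reversible Finsler manifold. With fixed constants they are stable under
measured Gromov-Hausdorff convergence, so the norms that occur can be arbitrarily
degenerate.

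In the discrete setting of \cite{Ol}, ellipticity at all scales follows from the
curvature bound, doubling, and a condition on a single step. Recall that a metric
space is \emph{$\eps$-geodesic} if any two points are joined by a finite chain
with steps at most $\eps$ whose lengths add up to their distance.

\begin{theorem}\label{thm:chains}
Let $K\in\R$, $\Lambda\ge1$ and $\eps_j\downarrow0$. Let $(X_j,\sfd_j)$ be proper
$\eps_j$-geodesic spaces and let $\mu^j$ be Markov kernels on $X_j$ with steps of
length at most $\eps_j$, reversible for Radon measures $\nu_j$ of full support.
Assume that for all $x,y\in X_j$
\begin{itemize}
\item[(a)] $W_1(\mu^j_x,\mu^j_y)\le(1-K\eps_j^2)\,\sfd_j(x,y)$;
\item[(b)] $\nu_j(B_{2r}(x))\le\Lambda\nu_j(B_r(x))$ for $\eps_j\le r\le1$;
\item[(c)] $\mu^j_x\big(\{z:\sfd_j(z,y)\le\sfd_j(x,y)-\eps_j/\Lambda\}\big)
\ge\Lambda^{-1}$ if $\sfd_j(x,y)\ge\eps_j$.
\end{itemize}
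Then every pointed measured Gromov-Hausdorff limit of the normalized spaces
$(X_j,\sfd_j,\nu_j)$ carries an elliptic diffusion with coarse Ricci curvature at
least $K$. In particular it satisfies the conclusions of Theorem \ref{thm:main}.
\end{theorem}

Condition (c) is automatic for the lazy random walk on a graph of bounded degree.
Hence \emph{every asymptotic cone of a doubling graph with non-negative Ollivier
curvature is rectifiable, with unique normed tangents almost everywhere}. For
graphs of bounded degree with finitely many triangles, doubling is itself a
consequence of the curvature bound \cite{Doub}. Conditions (b) and (c) are also
automatic for the walk $\mu_x=\mm|_{B_\eps(x)}/\mm(B_\eps(x))$ on an Ahlfors
regular geodesic space, which is reversible for $\mm(B_\eps(\cdot))\mm$. Such a
space is therefore rectifiable as soon as (a) holds along one sequence of radii.

We also prove that the dimension $n(x)$ is lower semicontinuous under convergence
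of spaces (Theorem \ref{thm:lsc}; for $\RCD(K,N)$-spaces this is due to Kitabeppu
\cite{Ki}). On the other hand the theorem of Bru\`e-Semola does not extend. In
Section \ref{sec:ex} we construct a space satisfying the assumptions of Theorem
\ref{thm:main} with open parts of dimensions $1$ and $3$. In particular our class
does not arise from $\RCD(K,N)$-spaces by bounded changes of distance and measure.

The difficulty in Theorem \ref{thm:main} is that \eqref{eq:curv} controls only
global Lipschitz constants, for a distance which is not the intrinsic distance of
the diffusion. It gives us no Bochner inequality and no Hessian estimate. As in
\cite{GMR} we consider tangents of tangents, but we compare them with Cheeger's
differentiable structure \cite{Ch}. By Cheeger-Kleiner-Schioppa \cite{CKS}, a
chart blows up to a submetry $\varphi$ from the tangent $Y$ onto a normed space
$V$, and the task is to show that $\varphi$ is injective. (The description of
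blow-ups in \cite{CKS} is also used in \cite{HL}, for a different curvature
condition.) There are two main steps.

First we show that a blow-up cannot acquire new coordinates. For this we
approximate a given function by one which has slope exactly $1$ at every point of
a ball and is almost superharmonic. It is a fixed point of the semigroup composed
with the maximal Lipschitz extension, a device introduced on graphs by
Hua-M\"unch \cite{HM}. It replaces the distance functions in the Cheeger-Colding
comparison with harmonic functions \cite{CC96}.

Second we show that, if $v$ is an exposed point of the unit ball of $V$, optimal
couplings of heat kernels move mass only along lifts of lines parallel to $v$.
Ellipticity then makes these lifts depend in a Lipschitz way on their starting
point, uniformly in their length. They fit together into a Lipschitz action of
$V$ on $Y$, and the first step forces this action to be transitive.

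Finally, we stress that we do not know how to produce a diffusion as above on a
general $\CD(K,N)$-space. The corresponding problem for those spaces is not
settled here.

\section{Preliminaries}

\subsection{Spaces with a diffusion}

We write $\Lip(f)$ for the Lipschitz constant of $f$, and
$\lip f(x):=\limsup_{y\to x}|f(y)-f(x)|/\sfd(x,y)$ for its slope. We disregard
the trivial case in which $X$ is a point. The class of quadruples
$(X,\sfd,\mm,p)$ satisfying \eqref{eq:curv}, \eqref{eq:mom} and \eqref{eq:hit} is
denoted by $\CC(K,\Lambda,R)$. Unless otherwise stated, $C$ denotes constants
depending only on $\Lambda$.

Put $P_tf(x):=\int f\,\d p_t(x,\cdot)$. By Kantorovich duality, \eqref{eq:curv}
means that $\Lip(P_tf)\le e^{-Kt}\Lip(f)$. From \eqref{eq:mom} and the semigroup
property we get
\begin{equation}\label{eq:disp}
|P_tf-f|\le\Lambda\Lip(f)\big(\sqrt t+t/R\big)\qquad\forall t\ge0 .
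\end{equation}
Since $\mm$ is invariant, integrating \eqref{eq:hit} in $x$ gives the doubling
property
\begin{equation}\label{eq:doub}
\mm(\bar B_r(y))\le\Lambda\,\mm(\bar B_{r/8}(y))\qquad\forall r\le R.
\end{equation}
Let $t\le R^2$ and let $Z_0,\dots,Z_N$ be the Markov chain with kernel $p_{t/N}$,
started at any point. Then
\begin{equation}\label{eq:max}
\PP\Big(\max_{k\le N}\sfd(Z_k,Z_0)\ge2\rho\Big)\le2\Lambda t^{3/2}\rho^{-3}
\qquad\forall\rho>0.
\end{equation}
Indeed, we may assume that $\delta:=\Lambda t^{3/2}\rho^{-3}\le\frac12$. After it
first reaches distance $2\rho$, the chain ends within distance $\rho$ of its
current position with probability at least $1-\delta$, whereas
$\PP(\sfd(Z_N,Z_0)\ge\rho)\le\delta$.

On an $\RCD(K,N)$-space, \eqref{eq:curv} is proved in \cite{AGS}, and ellipticity
follows from the Gaussian bounds of \cite{JLZ}. On a normed space \eqref{eq:curv}
holds with $K=0$ by translation invariance. On a closed manifold with a smooth,
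strongly convex, reversible Finsler metric, let $H$ be the squared dual norm and
let $u$ solve a Riemannian heat equation. Where $\d u\neq0$ we have
\[
(\partial_t-\Delta)H(\d u)\le-c|\nabla^2u|^2+c'|\d u|\,|\nabla^2u|+c'|\d u|^2
\le c''H(\d u)
\]
for some $c,c',c''>0$, and \eqref{eq:curv} follows from the maximum principle.

\subsection{Convergence and tangents}

We use pointed measured Gromov-Hausdorff convergence, realized by isometric
embeddings in a common proper space. As in \cite{GMR}, the measure of a space
pointed at $\bar x$ is normalized by $\int(1-\sfd(\cdot,\bar x))_+\,\d\mm=1$. The
set $\Tan(X,\sfd,\mm,x)$ consists of the limits of the normalized spaces
$(X,r_i^{-1}\sfd,c_i\mm,x)$ with $r_i\downarrow0$.

For spaces with a diffusion, convergence $X_i\to X$ also requires that
$p^i_{t_i}(x_i,\cdot)\to p_t(x,\cdot)$ in $W_1$ whenever $x_i\to x$ and
$t_i\to t$. In that case, if $f_i\to f$ locally uniformly with bounded Lipschitz
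constants, then $P^i_tf_i\to P_tf$ locally uniformly in space and time.

\begin{proposition}[Compactness]\label{prop:comp}
Every sequence of pointed normalized spaces in $\CC(K,\Lambda,R)$ has a
subsequence converging to a space in $\CC(K,\Lambda,R)$.
\end{proposition}

\begin{proof}
The spaces are geodesic and satisfy \eqref{eq:doub}, so they subconverge by
Gromov's theorem. The maps $(t,x)\mapsto p^i_t(x,\cdot)$ are locally
equicontinuous for $W_1$ by \eqref{eq:curv} and \eqref{eq:disp}, and their values
have locally bounded third moments. Hence they subconverge by the
Arzel\`a-Ascoli theorem. The semigroup law, the symmetry and \eqref{eq:curv} pass
to the limit by testing with Lipschitz functions. The bounds \eqref{eq:mom} and
\eqref{eq:hit} pass to the limit by semicontinuity.
\end{proof}

If we divide the distance by $r$ and replace $p_t$ by $p_{r^2t}$, a space in
$\CC(K,\Lambda,R)$ becomes a space in $\CC(r^2K,\Lambda,R/r)$. Thus every tangent
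carries a diffusion with which it belongs to $\CC(0,\Lambda,\infty)$. A
\emph{blow-up} at $x$ of a Lipschitz map $f:X\to\R^n$ is a locally uniform limit
of $r_i^{-1}(f-f(x))$ along such a converging sequence. A Lipschitz map $f$ is
\emph{harmonic} if $P_tf=f$ for all $t$.

\subsection{Differentiability}

A function $f$ is \emph{differentiable} at $x$ with respect to a Lipschitz map
$\phi:X\to\R^n$ if there is a unique linear form $\d f(x)$ on $\R^n$ such that
\[
f(y)-f(x)=\d f(x)\big(\phi(y)-\phi(x)\big)+o(\sfd(x,y)).
\]
A \emph{chart} is a pair $(U,\phi)$, with $U$ Borel, such that every Lipschitz
function is differentiable with respect to $\phi$ at $\mm$-a.e.\ point of $U$.
For a.e.\ $x\in U$ we put $n(x):=n$, and we denote by $\|\cdot\|_x$ the norm on
$\R^n$ dual to $\ell\mapsto\lip(\ell\circ\phi)(x)$. A map $\varphi:Y\to V$ to a
normed space is a \emph{submetry} if it is $1$-Lipschitz and for all $y\in Y$ and
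$w\in V$ there is $y'\in Y$ with $\varphi(y')=\varphi(y)+w$ and
$\sfd(y,y')=\|w\|$. We shall use the following known results, all of which are
local.

\begin{theorem}\label{thm:diff}
Let $(X,\sfd,\mm)$ be a proper geodesic space. Assume that on balls of
sufficiently small radius it is doubling and satisfies, for some $q<\infty$, a
weak $(1,q)$-Poincar\'e inequality for Lipschitz functions and their slopes. Then
countably many charts cover $\mm$-almost all of $X$ \cite{Ch,Ke}. Moreover, for
each chart $(U,\phi)$:
\begin{itemize}
\item[(i)] $\phi_\sharp(\mm|_U)\ll\mathscr L^n$ \cite{DMR};
\item[(ii)] for $\mm$-a.e.\ $x\in U$, every blow-up
$\varphi:(Y,\sfd_Y,\nn)\to(\R^n,\|\cdot\|_x)$ of $\phi$ is a submetry, and for
every unit vector $v$ the measure $\nn$ is an integral of arclength measures of
unit speed lines $\gamma:\R\to Y$ with $(\varphi\circ\gamma)'\equiv v$
\cite[Theorem 7.11 and Corollary 7.99]{CKS}.
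\end{itemize}
\end{theorem}

\section{Proof of the main result}

We first show that Theorem \ref{thm:diff} applies and that blow-ups of charts are
harmonic. We then prove that the dimension cannot increase in a limit. After that
we show that a blown-up chart which is again a chart is an isometry, and we
conclude the proof of Theorem \ref{thm:main}.

\subsection{Charts and their blow-ups}

In this subsection $X\in\CC(K,\Lambda,R)$. The first lemma combines the
forward-backward martingale decomposition of Lyons-Zheng, in the discrete form of
\cite{NPSS}, with a gap-filling iteration as in \cite{BL,EB}.

\begin{lemma}[Poincar\'e inequality]\label{lem:PI}
There are $q,C<\infty$ depending only on $\Lambda$ such that, for $f$ Lipschitz
and $\sfd(x,y)\le r\le R/C$,
\[
|f(x)-f(y)|\le Cr\Big(\avg_{B_{Cr}(x)}(\lip f)^q\,\d\mm\Big)^{1/q}.
\]
In particular Theorem \ref{thm:diff} applies to $X$, and a Lipschitz function
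whose slope vanishes a.e.\ is constant.
\end{lemma}

\begin{proof}
Let $t=4r^2$, let $N$ be even and put $\tau=t/N$. Let $\mathbb Q$ be the
$\sigma$-finite law of the chain $Z_0,\dots,Z_N$ with kernel $p_\tau$ and initial
measure $\mm$. It is invariant under time reversal. Put $B=B_{\lambda r}(x)$ and
\[
G=\big\{Z_0\in\bar B_{r/4}(x),\ Z_N\in\bar B_{r/4}(y),\ Z_k\in B\
\text{for all }k\big\}.
\]
By \eqref{eq:hit} and \eqref{eq:max}, for $\lambda=\lambda(\Lambda)$ large we have
$\mathbb Q(G)\ge\mm(\bar B_{r/4}(x))/(2\Lambda)$. Set
\[
D^\pm_k=1_B(Z_k)\big(f(Z_{k\pm1})-P_\tau f(Z_k)\big).
\]
On $G$ we have $f(Z_N)-f(Z_0)=\sum_{k\text{ odd}}(D_k^+-D_k^-)$. The $D_k^+$ are
pairwise orthogonal in $L^2(\mathbb Q)$ by the Markov property, and so are the
$D_k^-$ by reversibility. Therefore
\[
\int_G|f(Z_N)-f(Z_0)|^2\,\d\mathbb Q
\le2t\int_B\frac1\tau\int|f(w)-f(z)|^2\,p_\tau(z,\d w)\,\d\mm(z).
\]
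By \eqref{eq:mom}, the function of $z$ integrated on the right is at most
$\Lambda\Lip(f)^2$, and its upper limit as $\tau\to0$ is at most
$\Lambda(\lip f(z))^2$. Letting $N\to\infty$ we find $x'\in\bar B_{r/4}(x)$ and
$y'\in\bar B_{r/4}(y)$ with
\[
|f(x')-f(y')|\le Cr\Big(\avg_{B_{\lambda r}(x)}(\lip f)^2\,\d\mm\Big)^{1/2}.
\]
Apply this to the pairs $(x,x')$ and $(y',y)$ with $r/4$ in place of $r$, and
iterate. At stage $k$ there are $2^k$ pairs at distance at most $4^{-k}r$, all in
$B_{2r}(x)$. By \eqref{eq:doub} and H\"older's inequality, for $q\ge2$ the terms
produced at this stage add up to at most
\[
C\,2^{-k}r\,\Lambda^{k/q}
\Big(\avg_{B_{(\lambda+2)r}(x)}(\lip f)^q\,\d\mm\Big)^{1/q}.
\]
This is summable in $k$ for $q$ large. The gaps left at stage $k$ contribute at
most $2^{-k}r\Lip(f)$, which tends to $0$.
\end{proof}

\begin{lemma}[Blow-ups are harmonic]\label{lem:harm}
Let $f$ be Lipschitz. At $\mm$-a.e.\ point, every blow-up of $f$ is harmonic.
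\end{lemma}

\begin{proof}
We may assume that $f$ has compact support. By symmetry and \eqref{eq:mom},
$(P_t)$ is a strongly continuous self-adjoint contraction semigroup on
$L^2(\mm)$, and $t^{-1}\langle f-P_tf,f\rangle$ stays bounded as $t\to0$. The
spectral theorem then gives $\int_0^\infty\|P_tf-f\|_2^2\,t^{-2}\d t<\infty$. By
Fubini's theorem and doubling, for a.e.\ $x$ and all $j\in\N$ the function
\[
t\mapsto t^{-2}\avg_{B_{j\sqrt t}(x)}|P_tf-f|^2\,\d\mm
\]
is integrable near $0$. For $0<a<b$ and $r_i\downarrow 0$, its integral over
$[ar_i^2,br_i^2]$ thus tends to zero. This integral equals the corresponding
integral over $[a,b]$ for $r_i^{-1}(f-f(x))$ on the rescaled space. Hence a
blow-up $g$ satisfies $P_tg=g$ for a.e.\ $t$ and at a.e.\ point, and so
everywhere by continuity.
\end{proof}

\begin{lemma}[Caccioppoli inequality]\label{lem:cacc}
Let $R\ge2$ and let $u$ be bounded and Lipschitz. Assume that on $B_2(\bar x)$ we
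have $|u|\le M$ and, for a sequence of times $t\downarrow0$, $P_tu-u\le Mt$. Then
\[
\avg_{B_1(\bar x)}(\lip u)^2\,\d\mm\le CM\big(M+\Lip(u)\big).
\]
\end{lemma}

\begin{proof}
Put $e_t(x)=t^{-1}\int|u(z)-u(x)|^2p_t(x,\d z)$. We claim that
\begin{equation}\label{eq:lower}
\liminf_{t\downarrow0}e_t(x)\ge\frac{(\lip u(x))^2}{2\Lambda}
\qquad\text{for $\mm$-a.e.\ }x.
\end{equation}
By Theorem \ref{thm:diff}, at a.e.\ $x$ every blow-up of $u$ has the form
$\ell\circ\varphi$, where $\varphi$ is a submetry and $\|\ell\|=\lip u(x)$. It
takes the value $\|\ell\|$ at some point $y$ at distance $1$ from the base point,
so it is at least $\frac78\|\ell\|$ on $\bar B_{1/8}(y)$. Now \eqref{eq:lower}
follows from \eqref{eq:hit} on the tangent and the weak convergence of the
kernels.

Let $w=M-u$ and $L=\Lip(u)$. On $B_2(\bar x)$ we have $0\le w\le2M$ and
\[
te_t=P_t(w^2)-w^2+2w(P_tu-u)\le P_t(w^2)-w^2+4M^2t .
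\]
Let $\chi=\min\{1,(2-\sfd(\cdot,\bar x))_+\}$. By symmetry and \eqref{eq:mom},
\begin{align*}
\int\chi\big(P_t(w^2)-w^2\big)\d\mm
&=-\frac12\iint\big(\chi(z)-\chi(x)\big)\big(w^2(z)-w^2(x)\big)\,
p_t(x,\d z)\,\d\mm(x)\\
&\le\Lambda\,\mm(B_2(\bar x))\big(4MLt+L^2t^{3/2}\big).
\end{align*}
Divide by $t$, and conclude by \eqref{eq:lower}, Fatou's lemma and doubling.
\end{proof}

\subsection{The dimension does not increase in the limit}

For $\psi$ bounded and Lipschitz, let $J\psi:=\int_0^\infty e^{-t}P_t\psi\,\d t$.
We have $P_tJ\psi=e^t\big(J\psi-\int_0^te^{-s}P_s\psi\,\d s\big)$, so by
\eqref{eq:disp}
\begin{equation}\label{eq:res}
t^{-1}(P_tJ\psi-J\psi)\to J\psi-\psi\qquad\text{uniformly as }t\downarrow0 .
\end{equation}
The next lemma is the first of our two main uses of the curvature bound. It turns
information about the slope at a fixed scale into information at every point.

\begin{lemma}[Majorants of unit slope]\label{lem:major}
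Let $X\in\CC(-\kappa,\Lambda,1)$ with $0\le\kappa<1$, let $\bar x\in X$ and
$\delta>0$. Let $\psi$ be bounded and $(1-\kappa)$-Lipschitz, and put $h=J\psi$.
Assume that for every $y\in\bar B_2(\bar x)$ there is $y'\in X$ with
\begin{equation}\label{eq:sharp}
\sfd(y',\bar x)\ge8\Lambda,\qquad h(y)-h(y')\ge\sfd(y,y')-\delta .
\end{equation}
Then there is a $1$-Lipschitz function $f$ such that $\lip f=1$ at every point of
$B_2(\bar x)$ and
\[
0\le f-h\le2\delta,\qquad P_t(f-h)\le e^t(f-h)\quad\text{for all dyadic }t>0.
\]
\end{lemma}

\begin{proof}
Let $\tau=2^{-j}$, $\beta=e^{-\tau}$ and $A=X\setminus B_2(\bar x)$. The set $A$
is non-empty by \eqref{eq:sharp}. For a bounded $1$-Lipschitz function $g$ define
\[
Tg=\beta P_\tau g+(1-\beta)\psi,\qquad
Sg(y)=\inf_{a\in A}\big(g(a)+\sfd(a,y)\big).
\]
By \eqref{eq:curv} and the convexity of the exponential,
\[
\Lip(Tg)\le e^{-(1-\kappa)\tau}+(1-\kappa)(1-e^{-\tau})\le1 .
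\]
The function $Sg$ is bounded and $1$-Lipschitz, and $Sg\ge g$ with equality on
$A$. Both $T$ and $S\circ T$ are $\beta$-contractions, for the supremum distance,
of the complete space of bounded $1$-Lipschitz functions. Let $h_\tau$ and
$f_\tau$ be their respective fixed points. Then
$h_\tau=(1-\beta)\sum_{k\ge0}\beta^kP_{k\tau}\psi$, which converges uniformly to
$h$ as $\tau\to0$ by \eqref{eq:disp}. The difference $u=f_\tau-h_\tau$ satisfies
\begin{equation}\label{eq:super}
u\ge\beta P_\tau u\ \text{ on }X,\qquad u=\beta P_\tau u\ \text{ on }A .
\end{equation}
The first relation gives $\inf u\ge\beta\inf u$, so $u\ge0$. The second shows that
$M:=\sup u$ is attained at some $y\in\bar B_2(\bar x)$.

Take $y'$ as in \eqref{eq:sharp}. Run the chain $(Z_k)$ with kernel $p_\tau$ from
$y'$, and let $\sigma$ be its first entrance time in $B_2(\bar x)$. By
\eqref{eq:super}, $\beta^{k\wedge\sigma}u(Z_{k\wedge\sigma})$ is a martingale. By
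\eqref{eq:max}, $\PP(\sigma\le1/\tau)\le16\Lambda(8\Lambda-2)^{-3}\le\frac18$.
Evaluating the martingale at $k=1/\tau$ we get
\[
u(y')\le\big(e^{-1}+\tfrac18\big)M\le M/2 .
\]
On the other hand $f_\tau$ is $1$-Lipschitz, so \eqref{eq:sharp} gives
\[
M-u(y')\le\sfd(y,y')-\big(h_\tau(y)-h_\tau(y')\big)
\le\delta+2\sup|h_\tau-h|.
\]
Thus $M\le2\delta+o(1)$ as $\tau\to0$.

Let $f$ be a locally uniform limit of a subsequence of $(f_\tau)$. The
inequalities for $f-h$ follow from the bound on $M$ and from iterating
\eqref{eq:super}. Finally let $y\in B_2(\bar x)$. Since $X$ is geodesic, the
infimum defining $Sg(y)$ is attained on the compact sphere
$\{\sfd(\cdot,\bar x)=2\}$. As $f_\tau=Sf_\tau$, in the limit we find a point $a$
on this sphere with $f(y)=f(a)+\sfd(a,y)$. Then $f$ decreases at unit rate along
a geodesic from $y$ to $a$, so $\lip f(y)=1$.
\end{proof}

\begin{proposition}\label{prop:dim}
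Let $X_i\in\CC(-\kappa_i,\Lambda,2)$ with $\kappa_i\downarrow0$, and assume that
$(X_i,\bar x_i)\to(Y,\bar y)$. If there is a harmonic submetry $\varphi$ from $Y$
onto a normed space $W$ of dimension $k$, then
\[
\mm_i\big(\{x\in B_1(\bar x_i):n(x)<k\}\big)\to0 .
\]
\end{proposition}

\begin{proof}
Fix $\ell\in W^*$ of norm $1$. By extending, truncating and multiplying by
$1-\kappa_i$, we find bounded $(1-\kappa_i)$-Lipschitz functions $\psi_{i,\ell}$
on $X_i$ which converge locally uniformly to $\ell\circ\varphi$. Since
$\ell\circ\varphi$ is harmonic, \eqref{eq:disp} and dominated convergence show
that $h_{i,\ell}:=J\psi_{i,\ell}$ has the same limit.

Choose a unit vector $v$ with $\ell(v)=1$. For $y\in\bar B_2(\bar y)$ there is
$y'\in Y$ with $\sfd(y,y')=8\Lambda+3$ and
$\varphi(y')=\varphi(y)-(8\Lambda+3)v$. It follows that, for $i$ large,
$h_{i,\ell}$ satisfies \eqref{eq:sharp} with constants $\delta_i\to0$. Let
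$f_{i,\ell}$ be the function given by Lemma \ref{lem:major}.

Now fix a basis $\ell_1,\dots,\ell_k$ of $W^*$ made of unit vectors. For
$\ell=\sum c_j\ell_j$ put $H_{i,\ell}=\sum c_jh_{i,\ell_j}$, which depends
linearly on $\ell$. For $\|\ell\|=1$ write
\[
u_i:=f_{i,\ell}-H_{i,\ell}=(f_{i,\ell}-h_{i,\ell})+Jw_i,\qquad
w_i:=\psi_{i,\ell}-\sum c_j\psi_{i,\ell_j}.
\]
Both $w_i$ and $Jw_i$ tend to $0$ locally uniformly. By Lemma \ref{lem:major} and
\eqref{eq:res}, the function $u_i$ satisfies the assumptions of Lemma
\ref{lem:cacc} with constants $M_i\to0$, and $\Lip(u_i)$ is bounded. As
$|\lip H_{i,\ell}-1|\le\lip u_i$ on $B_1(\bar x_i)$, we obtain
\begin{equation}\label{eq:unit}
\avg_{B_1(\bar x_i)}|\lip H_{i,\ell}-1|^2\,\d\mm_i\to0 .
\end{equation}

For each $x\in X_i$ the map $\ell\mapsto\lip H_{i,\ell}(x)$ is a seminorm on
$W^*$. It is bounded by $L\|\ell\|$, with $L$ independent of $i$ and $x$. Apply
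\eqref{eq:unit} to the elements of a finite $(4L)^{-1}$-net of the unit sphere of
$W^*$. Outside a subset of $B_1(\bar x_i)$ whose measure tends to zero, the
seminorm is at least $\frac12$ on the net, and hence is a norm. At almost every
such point the linear map $\ell\mapsto\d H_{i,\ell}(x)$ is injective, so
$n(x)\ge k$.
\end{proof}

\begin{theorem}[Lower semicontinuity of the dimension]\label{thm:lsc}
Let $X_i\to X$ in $\CC(K,\Lambda,R)$ and let $k\in\N$. Then every weak limit of
the restrictions of $\mm_i$ to $\{n\le k\}\subset X_i$ is concentrated on
$\{n\le k\}\subset X$.
\end{theorem}

\begin{proof}
Such a limit has the form $\theta\mm$ with $0\le\theta\le1$. Suppose that
$\theta>0$ on a subset of $\{n>k\}$ of positive measure. By Theorem
\ref{thm:diff} and Lemma \ref{lem:harm}, this subset contains a Lebesgue point
$x$ of $\theta$ at which every blow-up of a chart is a harmonic submetry onto a
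normed space of dimension $n(x)>k$. Choose radii $r_j\downarrow0$ such that the
spheres of radius $r_j$ around $x$ are negligible, and along which the rescaled
spaces and charts converge. Call $Y$ the limit space.

By a diagonal argument there are indices $i(j)$ and points $x_j\in X_{i(j)}$ with
two properties. The spaces $X_{i(j)}$, pointed at $x_j$ and rescaled by $r_j$,
converge to $Y$. For $j$ large, the set $\{n\le k\}$ occupies a fraction at least
$\theta(x)/2$ of $B_{r_j}(x_j)$. This contradicts Proposition \ref{prop:dim}.
\end{proof}

\subsection{Harmonic submetries which are charts}

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $(Y,\sfd,\nn,p)\in\CC(0,\Lambda,\infty)$ and let $\varphi:Y\to V$ be a
harmonic submetry onto a finite-dimensional normed space. Assume that
$(Y,\varphi)$ is a chart, and that
\begin{equation}\label{eq:div}
\int\d g(v)\,\d\nn=0
\end{equation}
for all $v\in V$ and all compactly supported Lipschitz functions $g$. Then
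$\varphi$ is an isometry and $\varphi_\sharp\nn$ is a Haar measure.
\end{theorem}

\begin{proof}
Let $v$ be an exposed point of the unit ball of $V$. This means that there is
$\ell\in V^*$ of norm $1$ such that $\ell(w)=\|w\|$ exactly when $w$ is a
non-negative multiple of $v$. For $s\in\R$ and $y\in Y$ put
\[
F_s(y)=\big\{y'\in Y:\ \varphi(y')=\varphi(y)+sv,\ \sfd(y,y')=|s|\big\}.
\]
This set is compact and non-empty, and $y'\in F_s(y)$ if and only if
$y\in F_{-s}(y')$. Since $\varphi$ is $1$-Lipschitz, the choice of $\ell$ gives
\begin{equation}\label{eq:calib}
\ell\big(\varphi(y')-\varphi(y)\big)=\sfd(y,y')
\quad\Longleftrightarrow\quad y'\in F_{\sfd(y,y')}(y).
\end{equation}
Concatenating geodesics, and applying \eqref{eq:calib} to the two parts of a
geodesic, we deduce that
\begin{equation}\label{eq:semi}
F_{s+\sigma}(y)=\bigcup_{z\in F_\sigma(y)}F_s(z)\qquad\forall s,\sigma\ge0 .
\end{equation}
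In Steps 1 and 2 we take $s\ge0$. Negative times are treated by replacing
$(v,\ell)$ with $(-v,-\ell)$.

\smallskip\noindent\textbf{Step 1.}
\emph{If $x'\in F_s(x)$ and $y\in Y$, there is $y'\in F_s(y)$ with
$\sfd(x',y')\le C\sfd(x,y)$. The constant does not depend on $s$.}

Let $r=\sfd(x,y)>0$ and let $\pi$ be a $W_1$-optimal coupling of
$p_{r^2}(x,\cdot)$ and $p_{r^2}(x',\cdot)$. The curvature bound and the
harmonicity of $\varphi$ give
\[
\int\sfd(z,z')\,\d\pi\le s=\int\ell\big(\varphi(z')-\varphi(z)\big)\,\d\pi .
\]
The opposite inequality holds between the integrands, so $\pi$-a.e.\ pair
$(z,z')$ satisfies \eqref{eq:calib}. By \eqref{eq:hit}, the event
$\sfd(z,y)\le r/8$ has probability at least $1/\Lambda$. By \eqref{eq:mom}, the
event $\sfd(z',x')>2\Lambda r$ has probability less than $1/\Lambda$. Hence there
are $z,z'\in Y$ and $\sigma\ge0$ with
\[
z'\in F_\sigma(z),\qquad\sfd(z,y)\le r/8,\qquad\sfd(z',x')\le2\Lambda r .
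\]
The triangle inequality gives $|\sigma-s|\le(2\Lambda+2)r$. Using
\eqref{eq:semi} to prolong or shorten the segment from $z$ to $z'$, we find
$z''\in F_s(z)$ with $\sfd(z'',x')\le(4\Lambda+2)r$.

Repeat the construction with $(z,z'')$ in place of $(x,x')$, keeping $y$ fixed,
and stop if the first point reaches $y$. The first points converge to $y$. The
$k$-th displacement of the second points is at most $(4\Lambda+2)8^{1-k}r$, so
they converge to some $y'$ with $\sfd(x',y')\le Cr$. By continuity
$y'\in F_s(y)$.

\smallskip\noindent\textbf{Step 2.}
\emph{Each $F_s$ is single-valued and preserves $\nn$.}

Let $g$ be Lipschitz with compact support, and put
\[
g_s^+(y)=\max_{F_s(y)}g,\qquad g_s^-(y)=\min_{F_s(y)}g .
\]
These functions have compact support, and by Step 1 they are
$C\Lip(g)$-Lipschitz. By \eqref{eq:semi},
$g^+_{s+\sigma}(y)=\max_{F_\sigma(y)}g_s^+$. Hence $g_s^+$ is also Lipschitz in
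$s$, and at every point $y$ where $g^+_s$ is differentiable
\[
g^+_{s+\sigma}(y)=g_s^+(y)+\sigma\,\d g_s^+(y)(v)+o(\sigma)
\qquad\text{as }\sigma\downarrow0.
\]
Since $\varphi$ is a chart, this holds for a.e.\ $y$. By dominated convergence
and \eqref{eq:div}, the locally Lipschitz function
$s\mapsto\int g_s^+\,\d\nn$ has right derivative zero everywhere. The same
argument applies to $g_s^-$, so
\[
\int g_s^+\,\d\nn=\int g\,\d\nn=\int g_s^-\,\d\nn .
\]
The functions $g_s^+\ge g_s^-$ are continuous, so they coincide. As $g$ is
arbitrary, Step 2 follows.

Thus $(F_s)_{s\in\R}$ is a one-parameter group of measure preserving
$C$-Lipschitz maps. It satisfies $\varphi\circ F_s=\varphi+sv$, and its orbits
have unit speed.

\smallskip\noindent\textbf{Step 3.}
\emph{The flows $F$ and $G$ associated with two exposed points commute.}

Fix $s$ and put $\Theta_t=G_{-t}\circ F_s\circ G_t$. For every $y$ the curve
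$t\mapsto\Theta_t(y)$ is Lipschitz, and $\varphi$ is constant along it. Let $g$
be Lipschitz. The derivative of $t\mapsto g(\Theta_t(y))$ vanishes whenever $g$
is differentiable at $\Theta_t(y)$. Since each $\Theta_t$ preserves $\nn$, this
happens for a.e.\ $(t,y)$. By Fubini's theorem and continuity,
$g\circ\Theta_t=g\circ\Theta_0$ for all $t$. Hence $\Theta_t=F_s$.

\smallskip\noindent\textbf{Step 4.} \emph{Conclusion.}

By Straszewicz's theorem the unit ball of $V$ is the closed convex hull of its
exposed points. So there is a basis $v_1,\dots,v_n$ of $V$ made of exposed
points. By Step 3 their flows generate an action $(\Phi_w)_{w\in V}$ by measure
preserving maps, with
\[
\varphi\circ\Phi_w=\varphi+w,\qquad\sup_{w\in V}\Lip(\Phi_w)\le C^n .
\]
Moreover $w\mapsto\Phi_w(y)$ is Lipschitz, uniformly in $y$. Therefore
\[
\Pi(y):=\Phi_{-\varphi(y)}(y)
\]
is a Lipschitz retraction of $Y$ onto $\varphi^{-1}(0)$, and it is constant on
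orbits. Fix $o\in\varphi^{-1}(0)$ and let $g=\sfd(o,\Pi(\cdot))$. Wherever $g$ is
differentiable we have $\d g(v_j)=0$ for all $j$, and so $\lip g=0$. By Lemma
\ref{lem:PI}, $g$ is constant. Hence $\varphi^{-1}(0)=\{o\}$ and $Y$ is a single
orbit. So $\varphi$ is a bijective submetry, that is, an isometry, and
$\varphi_\sharp\nn$ is translation invariant.
\end{proof}

\subsection{Blowing up the charts to conclude}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:PI} it suffices to work in one chart $(U,\phi)$, of dimension
$n$. Let $x$ be a density point of $U$ at which Theorem \ref{thm:diff}(ii) holds,
and at which Lemma \ref{lem:harm} holds for the components of $\phi$. Almost
every point of $U$ is of this kind. Given $r_i\downarrow0$, pass to a subsequence
along which the rescaled spaces converge to some $Y\in\CC(0,\Lambda,\infty)$ and
the rescaled charts converge to a map $\varphi:Y\to V:=(\R^n,\|\cdot\|_x)$. Then
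$\varphi$ is a harmonic submetry.

Since $x$ is a density point of $U$, the rescaled measures restricted to $U$
converge to the whole measure $\nn$ of $Y$. By Theorem \ref{thm:lsc}, the charts
of $Y$ have dimension at most $n$ almost everywhere. On the other hand
$\lip(\ell\circ\varphi)\equiv\|\ell\|$ for all $\ell\in V^*$. So in any chart of
$Y$ the differentials of the $n$ components of $\varphi$ are linearly independent
almost everywhere, and therefore they form a basis. This means that
$(Y,\varphi)$ is a chart.

Let $g$ be Lipschitz with compact support on $Y$, and let $v\in V$ be a unit
vector. Along almost every line $\gamma$ of the representation in Theorem
\ref{thm:diff}(ii), the function $g$ is differentiable at $\gamma_s$ for a.e.\
$s$. At those times $(g\circ\gamma)'(s)=\d g(\gamma_s)(v)$. Integrating first in
$s$ and then in $\gamma$ we obtain \eqref{eq:div}. By Theorem \ref{thm:rigid},
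$\varphi$ is an isomorphism of $Y$ onto $V$ with its normalized Haar measure.
This space does not depend on the sequence $(r_i)$, and \eqref{eq:doub} on $Y$
gives $8^n\le\Lambda$. This proves (i).

Since all the blow-ups of $\phi$ at $x$ are isometries, we have
\[
\lim_{y\to x}\frac{\|\phi(y)-\phi(x)\|_x}{\sfd(x,y)}=1
\qquad\text{for $\mm$-a.e.\ }x\in U.
\]
Let $(\|\cdot\|_j)_{j\in\N}$ be a dense family of norms on $\R^n$. Then almost
all of $U$ is covered by the Borel sets
\[
U_{j,k}=\Big\{x\in U:\ \frac1{1+\eta}\le
\frac{\|\phi(y)-\phi(x)\|_j}{\sfd(x,y)}\le1+\eta
\ \text{ whenever }0<\sfd(x,y)<\tfrac1k\Big\}.
\]
Split $U_{j,k}$ into countably many Borel pieces of diameter less than $1/k$. On
each piece $\phi$ is $(1+\eta)$-bi-Lipschitz into $(\R^n,\|\cdot\|_j)$, and
Theorem \ref{thm:diff}(i) gives $\mm\ll\mathscr H^n$ there. Removing the
$\mm$-negligible set where the density vanishes we obtain (ii).
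\end{proof}

\section{Continuum limits of Markov chains}

In this section we prove Theorem \ref{thm:chains}. We drop the index $j$, and we
write $P$ for the Markov operator and $(Z_k)$ for the chain. Constants now depend
on $K$ and $\Lambda$, and $\eps$ is small. We need discrete versions of
\eqref{eq:mom} and \eqref{eq:hit}.

\begin{lemma}\label{lem:dmom}
If $r:=\eps\sqrt N\le1$, then $\E_x\max_{k\le N}\sfd^3(x,Z_k)\le Cr^3$ for every
$x$.
\end{lemma}

\begin{proof}
Carne's inequality \cite{Ca} states that for Borel sets $A,A'$
\[
\int_AP^N1_{A'}\,\d\nu\le2\sqrt{\nu(A)\nu(A')}\;e^{-\sfd(A,A')^2/(2r^2)} .
\]
Its proof uses only reversibility and the bound on the steps. By (b) and the
$\eps$-geodesic property, $\nu(B_{kr}(x))\le C^k\nu(B_r(x))$ for $k\in\N$. Take
$A=B_r(x)$ and sum over annuli $A'$. We find that the average of
$P^N\sfd(x,\cdot)$ over $B_r(x)$ is at most $Cr$. By (a) this function is
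$C$-Lipschitz, so $\E_x\sfd(x,Z_N)\le Cr$.

This bound holds for all starting points and all smaller numbers of steps. The
argument for \eqref{eq:max} then gives
$\PP_x(\max_{k\le N}\sfd(x,Z_k)\ge C'r)\le\frac12$ for all $x$. Since the steps
are at most $\eps\le r$, the strong Markov property yields
$\PP_x(\max_{k\le N}\sfd(x,Z_k)\ge m(C'+1)r)\le2^{-m}$ for every $m\in\N$.
\end{proof}

\begin{lemma}\label{lem:dhit}
There is $c>0$ with the following property. If $r\le1$, $\eps\le cr$,
$N=\lfloor r^2/\eps^2\rfloor$ and $\sfd(x,y)\le1.01\,r$, then
$\PP_x\big(Z_N\in B_{r/8}(y)\big)\ge c$.
\end{lemma}

\begin{proof}
After rescaling we may assume $r=1$. Let $\rho=\frac1{50}$, $A=\bar B_\rho(y)$ and
$\beta=(1+(1+|K|)\eps^2)^{-1}$. Let $S$ be the maximal $1$-Lipschitz extension
from $A$, defined as in Lemma \ref{lem:major}. By (a), $g\mapsto S(\beta Pg)$ is a
contraction of the complete space of $1$-Lipschitz functions at bounded distance
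from $\sfd(y,\cdot)$. Its fixed point $f$ satisfies $f=Sf$ and $f\ge\beta Pf$,
with equality on $A$.

Let $\sigma$ be the minimum of the exit time from $A$ and of
$N_0=\lfloor c_0\eps^{-2}\rfloor$. By Lemma \ref{lem:dmom} we can fix $c_0>0$ so
that $\PP_y(\sigma=N_0)\ge\frac12$. We have
$f(y)=\E_y[\beta^\sigma f(Z_\sigma)]$ and $|f(Z_\sigma)-f(y)|\le\rho+\eps$. Hence
$|f(y)|\,\E_y(1-\beta^\sigma)\le\rho+\eps$, and so $|f(y)|\le C$. The function
$g=f-f(y)$ therefore satisfies
\begin{equation}\label{eq:lapl}
\sfd(y,\cdot)-2\rho\le g\le\sfd(y,\cdot),\qquad
Pg-g\le C_1\eps^2\ \text{ on }B_3(y).
\end{equation}
If $g(z)>2\rho$, then $g(z)=g(a)+\sfd(a,z)$ for some $a\in A$ with
$\sfd(a,z)>\rho\ge\eps$. By (c) it follows that
\begin{equation}\label{eq:var}
\E_z|g(Z_1)-g(z)|^2\ge\Lambda^{-3}\eps^2\qquad\text{whenever }g(z)>2\rho .
\end{equation}

We now use a barrier of Krylov-Safonov type,
\[
w_k=e^{-\alpha k\eps^2}\big(4\rho+k\eps^2-g\big)_+^3,\qquad0\le k\le N .
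\]
We claim that $Pw_k\ge w_{k+1}-C\eps^3$ for $k<N$, if $\alpha$ is large. Outside
$B_3(y)$ we have $w_{k+1}=0$. For $z\in B_3(y)$ put
$s=(4\rho+k\eps^2-g(z))_+\le2$, and note that $s<2\rho$ implies $g(z)>2\rho$.
Taylor's formula, \eqref{eq:lapl} and \eqref{eq:var} give
\[
e^{\alpha k\eps^2}(Pw_k-w_{k+1})(z)\ge
\eps^2s\Big(\alpha s^2-3(C_1+1)s+3\Lambda^{-3}1_{\{s<2\rho\}}\Big)
-C_\alpha\eps^3 .
\]
The bracket is non-negative for
$s<s_0:=\min\{2\rho,\Lambda^{-3}(C_1+1)^{-1}\}$. It is also non-negative for
$s\ge s_0$ if we take $\alpha=3(C_1+1)/s_0$. This proves the claim.

Iterating the claim we get
\[
P^Nw_0(x)\ge w_N(x)-C\eps\ge e^{-\alpha}(3\rho)^3-C\eps .
\]
Since $w_0\le1_{B_{6\rho}(y)}$ and $6\rho<\frac18$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chains}]
The limit space is proper and geodesic, and by (b) its measure has full support.
Let $p^j_t$ be the kernel of $\lfloor t/\eps_j^2\rfloor$ steps of the $j$-th
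chain. By (a) and Lemma \ref{lem:dmom}, the maps $(t,x)\mapsto p^j_t(x,\cdot)$ are
asymptotically equicontinuous for $W_1$ and have locally bounded third moments.
As in Proposition \ref{prop:comp}, they subconverge to a diffusion on the limit
space. Condition (a) gives \eqref{eq:curv}. Lemmas \ref{lem:dmom} and
\ref{lem:dhit} give \eqref{eq:mom} and \eqref{eq:hit} with $R=1$ and a new
constant $\Lambda$.
\end{proof}

\section{The dimension need not be constant}\label{sec:ex}

\begin{proposition}
There is a compact space satisfying the assumptions of Theorem \ref{thm:main}
which has an open subset of dimension $1$ and an open subset of dimension $3$.
\end{proposition}

The shape of the example, a cusp attached to a segment, is that of Magnabosco's
$\CD(0,N)$-space of non-constant dimension \cite{Ma}.

\begin{proof}
Let $h_0\ge0$ be a smooth function on $S^1=\R/2\pi\mathbb Z$ vanishing exactly on
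$[\pi,2\pi]$. Let $h=\delta+h_0$ with $\delta\in(0,1]$. We take $h_0$ so small in
$C^2$ that $|h'|\le1$ and $4hh''+12h'^2\le3$. On $S^1\times S^2$ consider the
product measure, together with the Finsler norm and the symmetric generator
\[
F(\xi,\zeta)=\big(\xi^4+h(x)^4|\zeta|^4\big)^{1/4},\qquad
L=\partial_x^2+h(x)^{-2}\Delta_{S^2}.
\]
We show that these spaces lie in a class $\CC(K,\Lambda,1)$ independent of
$\delta$. By Proposition \ref{prop:comp} their limit as $\delta\to0$ then lies in
the same class. This limit is three-dimensional over $(0,\pi)$ and is a segment
of positive measure over $(\pi,2\pi)$.

\emph{Curvature.} Let $(x_t,z_t)$ be the diffusion generated by $L$, driven by
independent Brownian motions $B$ in $\R$ and $W$ in $T_{z_t}S^2$. Keep $\xi$
constant, and let $\zeta_t\in T_{z_t}S^2$ solve the covariant It\^o equation
\[
D\zeta=-\sqrt2\,h'h^{-2}\xi\,\d W-h^{-2}\zeta\,\d t .
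\]
If $\partial_tu=Lu$ and $\nabla$ denotes the gradient on $S^2$, then
\[
(\partial_t-L)\partial_xu=-2h'h^{-3}\Delta_{S^2}u,\qquad
(\partial_t-L)\nabla u=-h^{-2}\nabla u .
\]
By It\^o's formula, $\d u_{T-t}(\xi,\zeta_t)$ is therefore a martingale. The
vector $\omega=h\zeta$ satisfies
\[
D\omega=\sqrt2\,\frac{h'}h\big(\omega\,\d B-\xi\,\d W\big)
+\Big(\frac{h''}h-\frac1{h^2}\Big)\omega\,\d t .
\]
So the drift of $F^4=\xi^4+|\omega|^4$ equals
\[
h^{-2}\Big(16h'^2\xi^2|\omega|^2-(4-4hh''-12h'^2)|\omega|^4\Big)
\le64\,\frac{h'^4}{h^2}\,\xi^4\le256\,\|h_0''\|_\infty^2\,F^4 .
\]
Here we used the inequality $h'^2\le2\|h''\|_\infty h$, valid for non-negative
functions. Hence $\E F(\xi,\zeta_T)\le e^{-KT}F(\xi,\zeta_0)$ with
$K=-64\|h_0''\|^2_\infty$. Together with the martingale property this gives
$\Lip(u_T)\le e^{-KT}\Lip(u_0)$ for smooth $u_0$, and \eqref{eq:curv} follows by
approximation.

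\emph{Ellipticity.} The process $x_t$ is a Brownian motion. Conditionally on it,
$z_t$ is a Brownian motion on $S^2$ run for the time
$A_t=\int_0^th(x_s)^{-2}\d s$. We have
\[
\sfd\big((x_0,z_0),(x_t,z_t)\big)\le3\max_{s\le t}|x_s-x_0|
+\min_{s\le t}h(x_s)\;\sfd_{S^2}(z_0,z_t)
\]
and $\min_{s\le t}h(x_s)\sqrt{A_t}\le\sqrt t$. This gives \eqref{eq:mom}.

Let $(x',z')$ be within distance $r\le1$ of $(x_0,z_0)$, and put $H=h(x')$. With
probability bounded below, $x_s$ stays within $2r$ of $x_0$ up to time $r^2$ and
ends within $r/32$ of $x'$. We condition on such a path. If $H\ge6r$, then
$A_{r^2}$ is comparable to $r^2/H^2$ and $\sfd_{S^2}(z_0,z')\le2r/H$. If $H<6r$,
then $A_{r^2}\ge1/81$. In both cases $z_{r^2}$ lies within $r/(32H)$ of $z'$ with
probability bounded below. This gives \eqref{eq:hit}.
\end{proof}

\end{document}
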